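# Future complete vacuum spacetimes on the three-torus without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that small vacuum perturbations of a flat three-torus with no approximate translation symmetry are causally geodesically complete in their expanding direction. Although there is no matter and no cosmological constant, they approach a radiation-type Friedmann metric $-dt^2+t\,g_\infty$. It follows that every closed flat three-manifold carries a nonempty open set of vacuum data with future complete developments. The proof adapts the corrected-energy method used by Fajman, Maliborski, Ofner, Oliynyk and Wyatt for the cosmological Euler–Poisson system.

## 1. Introduction

A basic problem for the equations $\mathrm{Ric}(\mathbf g)=0$ with a closed three-dimensional Cauchy surface is to describe the expanding direction without symmetry assumptions. In the picture of Fischer–Moncrief [11] and Anderson [1], hyperbolic pieces expand linearly and the rest collapses after rescaling. The simplest collapsing topology is $\mathbb T^3=\mathbb R^3/\mathbb Z^3$.

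### Previous results

* **Vacuum, no symmetry.** Andersson and Moncrief [2] proved future stability of the Milne model, whose slices are hyperbolic.
* **Vacuum, with symmetry.** On $\mathbb T^3$, Ringström [19] proved future completeness of Gowdy spacetimes. For $\mathbb T^2$ symmetry see [3, 15, 20]. Choquet-Bruhat and Moncrief [9] treated $U(1)$-symmetric data over surfaces of genus at least two.
* **Conditional results.** Anderson [1] and Lott [16] describe rescaling limits under a priori assumptions, principally $|\mathrm{Rm}|=O(t^{-2})$.
* **Decelerated expansion driven by matter.** On $\mathbb T^3$, Bernhardt [4] proved stability of scalar-field cosmologies with scale factor $t^\alpha$, $2/3<\alpha<1$. Bernhardt, Fajman and Wyatt [5] treated Einstein–de Sitter universes, where $\alpha=2/3$.

It is a classical heuristic that gravitational waves gravitate like radiation [6, 14]. Vacuum tori filled with waves were recently evolved numerically in [22]. To my knowledge, however, no open set of vacuum data on any closed non-hyperbolic three-manifold was known to have future complete developments.

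### New results

Our sign convention makes the second fundamental form $K$ positive for expansion. Coordinates are *harmonic* if $g^{kl}\Gamma^i_{kl}=0$.

**Theorem 1.** Fix an integer $s\ge10$ and $L\ge2$. There are $\varepsilon_0,\beta>0$ such that the following holds for $0<\varepsilon\le\varepsilon_0$. Let $(g_0,K_0)$ be smooth vacuum data on $\mathbb T^3$ with constant mean curvature (CMC) and unit volume, in harmonic coordinates. Assume
$$L^{-1}I<g_0<LI,\qquad \|\partial g_0\|_{H^s}+\|K_0\|_{H^s}<L\varepsilon,\tag{1}$$
$$\|\partial_vg_0\|_{L^2}+\|\partial_vK_0\|_{L^2}>\varepsilon\quad\text{for every unit vector }v\in\mathbb R^3.\tag{2}$$
Then $\operatorname{tr}K_0\ne0$. Orient time so that $\operatorname{tr}K_0>0$.

**(a)** The maximal globally hyperbolic development is future timelike and null geodesically complete. The future of the initial slice is foliated by CMC Cauchy surfaces.

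**(b)** In this foliation $\mathbf g=-N^2dt^2+\bar g_{ij}(dx^i+\bar X^idt)(dx^j+\bar X^jdt)$ for $0\le t<\infty$. There is a constant positive definite matrix $g_\infty$ such that, as $t\to\infty$,
$$\|t^{-1}\bar g-g_\infty\|_{H^{s+1}}=O(t^{-\beta}),\qquad \|N-1\|_{H^{s+2}}+t^{1/2}\|\bar X\|_{H^{s+2}}=O(t^{-1}),\qquad t\operatorname{tr}K\to\tfrac32 .$$

**(c)** For large $t$, $\sup_x|\mathrm{Rm}|$ lies between two positive multiples of $t^{-3/2}$. The norm is defined using the unit normal to the slices.

Condition (2) excludes approximate translation symmetries. Some such condition is necessary, since (b) fails for static and Kasner tori. We make no claim about small data that violate it.

**Corollary 2.**

**(i)** Let $(g_\lambda,K_\lambda)$ be a smooth curve of CMC vacuum data on $\mathbb T^3$ which at $\lambda=0$ is a constant metric with $K=0$. Suppose that the nonzero frequencies occurring in the transverse traceless part of $\partial_\lambda(g_\lambda,K_\lambda)|_{\lambda=0}$ span $\mathbb R^3$. Then (a)–(c) hold for all small $\lambda\neq0$.

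**(ii)** On every closed flat three-manifold, the smooth vacuum data with future causally complete development contain a $C^\infty$-open set whose closure contains all flat static data. Openness is in the space of all vacuum data, CMC or not. On a finite cover, (a)–(c) hold to the future of some Cauchy surface.

In particular, the bound $|\mathrm{Rm}|=O(t^{-2})$ fails on an open set of data.

### Method

In [10], expansion damps only the fluid velocity. Adding a small indefinite cross term to the energy shares the damping with the density and gives the sharp decay rate. We use this idea twice: to obtain the exact decay rate $a^{-1}$ of the waves, where $a$ is the scale factor, and to make the mean geometry converge.

Here the waves themselves drive the expansion, and $a$ grows linearly in conformal time. The cubic terms in the energy estimate are therefore as large as the damping. We remove them by a further correction, in the spirit of normal forms and modified energies [13, 21]. This works because three collinear gravitational waves do not interact, a fact known in wave turbulence [12]. We need a quantitative version with no loss of derivatives. The splitting into means and oscillations follows [4, 10], and the gauge is adapted from [2].

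## 2. The reduced equations

### Gauge

Write
$$\mathbf g=a(\tau)^2\big(-N^2d\tau^2+g_{ij}(dx^i+X^id\tau)(dx^j+X^jd\tau)\big),\qquad a(0)=1.$$
The slices are CMC, with shape operator $a^{-1}(A^i{}_j+H(\tau)\delta^i_j)$ and $A$ trace-free. The coordinates are harmonic for $g$, and
$$\int d\mu_g=\int N\,d\mu_g=1,\qquad\int X=0 .$$
Integrals with no indicated measure are over $\mathbb T^3$ with respect to $dx$.

This gauge exists for a short time if $H(0)>0$. The data have a smooth development [7, 8]. Since $-\Delta+|K|^2$ is invertible, the initial slice lies in a smooth CMC foliation [17]. Harmonic coordinates on nearby slices solve a linear elliptic equation and are unique up to translation. The normalizations then fix $a$, $\tau$ and the translations.

Let a prime denote $\partial_\tau$, let "tf" denote the trace-free part, and let $\Delta_g=g^{kl}\partial_k\partial_l$ act on components. The ADM equations give $a'=Ha$ and
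$$g'=2NA+2H(N-1)g+\mathcal L_Xg,\tag{3}$$
$$(A^i{}_j)'=(1-3N)HA^i{}_j+(\nabla^i\nabla_jN-NR^i{}_j)^{\rm tf}+\mathcal L_X(A^i{}_j),\tag{4}$$
$$H'=-\tfrac13\int N|A|_g^2\,d\mu_g,\qquad R=|A|_g^2-6H^2,\qquad\nabla^iA_{ij}=0,\tag{5}$$
$$\begin{aligned}\Delta_gN&=N(|A|_g^2+3H^2)-\int N(|A|_g^2+3H^2)\,d\mu_g,\\ \Delta_gX^j&=2N\Gamma^j_{kl}A^{kl}-2A^{jk}\partial_kN+Hg^{jk}\partial_kN.\end{aligned}\tag{6}$$
The last equation is the time derivative of $\partial_i(\sqrt{\det g}\,g^{ij})=0$. In harmonic coordinates,
$$R_{ij}=-\tfrac12\Delta_gg_{ij}+(g^{-1}*g^{-1}*\partial g*\partial g)_{ij},\tag{7}$$
where $*$ denotes a universal linear combination of contractions.

### Bootstrap assumptions

With all indices down, put
$$\gamma=\int g,\qquad h=g-\gamma,\qquad\sigma=\int A,\qquad p=2(A-\sigma),\qquad\rho=\varepsilon/a.$$
From now on, unmarked norms, traces, matrix products and raised indices refer to the flat metric $\gamma(\tau)$. The symbols $g^{kl}$, $A^i{}_j$ and $R^i{}_j$ keep their meaning. Frequencies lie in $2\pi\mathbb Z^3$. We write $|\xi|$ for the $\gamma$-length, $\nu=\xi/|\xi|$, and $\langle\xi\rangle$ for the usual time-independent Euclidean weight.

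In Sections 2–7 we assume that, on $[0,T]$,
$$M^{-1}I\le\gamma\le MI,\qquad\|h\|_{H^{s+1}}+\|p\|_{H^s}+|\sigma|\le M\rho,\qquad M^{-1}\rho\le H\le M\rho.\tag{B}$$

**Constants.** Positive constants $c_0,C_0$ depend only on $s$ and $L$. Constants $C$, and those in $O(\cdot)$, may also depend on $M$. None depends on $T$, $\varepsilon$ or a frequency. We take $\varepsilon$ small depending on $M$. The symbol $O_m(\cdot)$ denotes a bound in $H^m$. Our aim is to recover (B) with $C_0$ in place of $M$.

For $\xi\ne0$, let $\mathrm{TT}(\nu)$ be the space of complex symmetric trace-free two-tensors transverse to $\nu$. Let $\Pi_\xi$ be the orthogonal projection onto it, and $\Pi$ the corresponding Fourier multiplier. Put
$$e_\xi=|\hat p(\xi)|^2+|\xi|^2|\hat h(\xi)|^2,\qquad S^i{}_j=\int A^i{}_j .$$

**Lemma 3.** We have $N-1,\,X=O_{s+2}(\rho^2)$, and
$$h-\Pi h=O_{s+1}(\rho^2),\qquad p-\Pi p=O_s(\rho^2).\tag{8}$$
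Moreover $\gamma'=2\sigma+O(\rho^3)$ and $\sigma',H',\rho'=O(\rho^2)$. The oscillating parts satisfy
$$\begin{aligned}h'&=X\cdot\partial h+Np+\mathcal L_X\gamma+O_{s+1}(\rho^3),\\ p'&=X\cdot\partial p+N\Delta_gh+\mathcal R+O_s(\rho^3),\\ \mathcal R&=-2Hp+2(\sigma p+p\sigma)+Q+2\partial^2N+f\gamma+\varsigma .\end{aligned}\tag{9}$$
Here $Q=p*p+\partial h*\partial h$ with contractions by $\gamma$, the function $f$ is $O_s(\rho^2)$, and $\varsigma=O(\rho^2)$ is independent of $x$. Finally,
$$6H^2=|\sigma|^2+\tfrac14\sum e_\xi+O(\rho^3),\tag{10}$$
$$(S^i{}_j)'=-2HS^i{}_j+\tfrac14\sum(\xi^i\xi_j)^{\rm tf}|\hat h(\xi)|^2+O(\rho^3).\tag{11}$$

*Proof.* Since $H^s$ is an algebra, perturbing $\Delta_\gamma$ gives $\|u-\int u\|_{H^{s+2}}\le C\|\Delta_gu\|_{H^s}$. With (6) and the normalizations, this bounds first $N-1$ and then $X$.

The trace of (7) and the constraint for $R$ give $\Delta_\gamma\operatorname{tr}h=O_{s-1}(\rho^2)$. The harmonic condition gives $\operatorname{div}h-\frac12\partial\operatorname{tr}h=O_s(\rho^2)$. Since $A$ is trace-free and divergence-free for $g$, we also have $\operatorname{tr}p=O_s(\rho^2)$ and $\operatorname{div}p=O_{s-1}(\rho^2)$. These four bounds imply (8).

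The mean and oscillating part of (3) give the equations for $\gamma$ and $h$. Lowering the index in (4) gives
$$A'=2NAg^{-1}A-(N+1)HA+(\nabla^2N-N\,\mathrm{Ric})^{\rm tf}+\mathcal L_XA.$$
The trace removed here is $O_s(\rho^2)$ by (5). Inserting (7) and $A=\sigma+p/2$ gives the equation for $p$ and the bound on $\sigma'$. The bounds on $H'$ and $\rho'=-H\rho$ are immediate.

Equations (10) and (11) follow by integrating the constraint for $R$ and (4), once we show
$$\int R^i{}_j=-\tfrac14\int\langle\partial^ih,\partial_jh\rangle+O(\rho^3).\tag{12}$$
As a function of $h$, the left side has no constant or linear term. By (8) we may therefore assume $h=\Pi h$. Use $\gamma$-orthonormal coordinates. Then $\Gamma^k_{kl}=O(\rho^2)$, so modulo $O(\rho^3)$, integration by parts gives
$$\int R_{ij}=-\int\Gamma^k_{il}\Gamma^l_{jk}=-\tfrac14\int\partial_ih_{kl}\partial_jh_{kl}+\tfrac12\int\partial_lh_{ki}\partial_lh_{kj}.$$
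Raising the index with $g$ adds $\frac12\int h_{ik}\Delta_\gamma h_{kj}$, which cancels the last term. ∎

### Consequences

Equation (9) implies
$$h'=p+O_s(\rho^2),\qquad p'=\Delta_\gamma h+O_{s-1}(\rho^2).\tag{13}$$
Thus $u^\pm_\xi=\hat p(\xi)\pm i|\xi|\hat h(\xi)$ satisfies
$$u_\xi^\pm=O(\rho\langle\xi\rangle^{-s}),\qquad(u_\xi^\pm)'=\pm i|\xi|u^\pm_\xi+O(\rho^2\langle\xi\rangle^{1-s}).\tag{14}$$
For $0\le j\le s$, let $\psi=\partial^jh$ and $\pi=\partial^jp$ be the full tensors of $j$-th derivatives. Since $Ng^{kl}=\gamma^{kl}-h^{kl}+O_{s+1}(\rho^2)$, differentiating (9) gives
$$\begin{aligned}\psi'&=X\cdot\partial\psi+N\pi+\partial^j\mathcal L_X\gamma+O_1(\rho^3),\\ \pi'&=X\cdot\partial\pi+N\Delta_g\psi-[\partial^j,h^{kl}]\partial_k\partial_lh+\partial^j\mathcal R+O_0(\rho^3).\end{aligned}\tag{15}$$

At $\tau=0$, (2) gives $\sum(\xi\cdot v)^2e_\xi\ge c_0\varepsilon^2$, and (1) gives $\sum\langle\xi\rangle^4e_\xi\le C_0\varepsilon^2$. By Cauchy–Schwarz,
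$$\sum(\xi\cdot v)^2\langle\xi\rangle^{-2}e_\xi(0)\ge c_0\varepsilon^2\quad\text{for all Euclidean unit vectors }v.\tag{16}$$
The proof of (10) uses only the constraints, the harmonic condition and bounds of the form (1) on a single slice. Hence $|H(0)|\ge c_0\varepsilon$. After orienting time, (B) holds initially with $C_0$ in place of $M$.

## 3. The quadratic correction

Fix $\delta=1/5$. We write $\mathcal N_m$ for any function of $\tau$ of the form
$$F'+G,\qquad F=O(\rho^{m-1+\delta}),\quad G=O(\rho^{m+\delta}).$$
Such a term is removed from an evolution equation by subtracting the correction $F$ from the unknown. There are two rules.

* If $b=O(\rho^j)$ and $b'=O(\rho^{j+1})$, then $b\,\mathcal N_m=\mathcal N_{m+j}$, by the product rule. This applies to $H$, $\sigma$, powers of $\rho$, and smooth functions of $\gamma$.
* Since $\rho'\le-\rho^2/M$, for $\tau_1\le\tau_2$ we have
$$\int_{\tau_1}^{\tau_2}\rho^{1+\delta}d\tau=O(\rho(\tau_1)^\delta),\qquad\int_{\tau_1}^{\tau_2}\mathcal N_1\,d\tau=O(\rho(\tau_1)^\delta).\tag{17}$$

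The analogues of the cross term in [10] are $\hat p\otimes\overline{\hat h}$ and $\int\langle\partial^sp,\partial^sh\rangle$. Differentiating them with (13) yields
$$\hat p\otimes\overline{\hat p}-|\xi|^2\hat h\otimes\overline{\hat h}=\langle\xi\rangle^{-2s}\mathcal N_2,\qquad\|\partial^sp\|_{L^2}^2-\|\partial^{s+1}h\|_{L^2}^2=\mathcal N_2.\tag{18}$$

## 4. The cubic correction

For $0\le j\le s$, a *wave field of order $j$* is $\partial^jp$ or $\partial^{j+1}h$. We also count $h$ as a wave field of order $0$. All wave fields have mean zero.

**Proposition 4.** Let $Z_1,Z_2,Z_3$ be wave fields, with $Z_1$ of order $j$. Let $\mathcal C$ be any complete contraction by $\gamma$. Then, uniformly in $\eta\ne0$,
$$\sum_\xi\mathcal C\big(\hat Z_1(\eta),\hat Z_2(\xi),\hat Z_3(-\xi-\eta)\big)=\langle\eta\rangle^{1+j-s}\mathcal N_3.\tag{19}$$

*Proof.* **Step 1: half waves.** For a symbol $\alpha(x,\xi)=\sum_\theta\alpha_\theta(\xi)e^{i\theta\cdot x}$, put $\mathrm{Op}(\alpha)u=\sum_\xi\alpha(x,\xi)\hat u(\xi)e^{i\xi\cdot x}$. Its norm from $H^d$ to $L^2$ is at most $C\sum_\theta\sup_\xi\langle\xi\rangle^{-d}|\alpha_\theta(\xi)|$.

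Let $\omega=|\xi|_g$, $\Lambda=\mathrm{Op}(\omega)$ and $|D|=\mathrm{Op}(|\xi|)$. The $\theta$-th coefficient of $\omega-|\xi|$ is positively homogeneous of degree one in $\xi$, with Lipschitz constant $O(\rho\langle\theta\rangle^{-10})$. The same holds for $\omega'$, because $g'=O_s(\rho)$. Also,
$$\big(\Lambda\,\mathrm{Op}(\alpha)-\mathrm{Op}(\omega\alpha)\big)e^{i\xi\cdot x}=\sum_{\theta,\vartheta}\big(\omega_\theta(\xi+\vartheta)-\omega_\theta(\xi)\big)\alpha_{\vartheta}(\xi)e^{i(\xi+\theta+\vartheta)\cdot x},$$
and the difference on the right is $O(\langle\theta\rangle^{-10}|\vartheta|)$. Take $\alpha=N$, $iX\cdot\xi$ and $\omega$. We find that $[\Lambda,N]$ has norm $O(\rho)$ on $L^2$, and that
$$\Lambda-|D|,\qquad\Lambda',\qquad[\Lambda,X\cdot\partial],\qquad\Lambda^2+\Delta_g$$
have norm $O(\rho)$ from $H^1$ to $L^2$.

For $0\le k\le s$, set $w_k^\pm=\partial^kp\pm i\Lambda\partial^kh=O_0(\rho)$. These operator bounds and (15) give
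$$(w_k^\pm)'=\pm i|D|w_k^\pm+i\,\mathrm{Op}(\ell^\pm)w_k^\pm+O_0(\rho^2),\qquad\ell^\pm=X\cdot\xi\pm(N\omega-|\xi|).\tag{20}$$
The symbols $\ell^\pm$ are scalar, vanish at $\xi=0$, and satisfy
$$|\ell^\pm_\theta(\xi)-\ell^\pm_\theta(\zeta)|\le C\rho\langle\theta\rangle^{-10}|\xi-\zeta|,\qquad\ell^\mp_\theta(-\xi)=-\ell^\pm_\theta(\xi).\tag{21}$$

**Step 2: reduction to transverse traceless waves.** Let $Z$ have order $k$, and let $P_\xi$ be the orthogonal projection onto $\nu^{\otimes k}\otimes\mathrm{TT}(\nu)$. By (8) and Step 1,
$$\hat Z(\xi)=\sum_\pm m^\pm(\xi)\hat w_k^\pm(\xi)\qquad(\xi\neq0)$$
up to an error $O(\rho^2)$ in $\ell^2$. Here
$$m^\pm=\tfrac12P_\xi,\qquad\pm\tfrac12\nu\otimes P_\xi,\qquad\pm(2i|\xi|)^{-1}P_\xi$$
for $Z=\partial^kp$, $\partial^{k+1}h$ and $h$ respectively. Use this for $Z_2$ and $Z_3$. For $Z_1$, use the same formula with $(i\eta)^{\otimes j}\otimes u_\eta^\pm$ in place of $\hat w_j^\pm(\eta)$. Its error is $O(\rho^2\langle\eta\rangle^{j-s})$.

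Up to $O(\rho^4\langle\eta\rangle^{j-s})$, the left side of (19) is now a finite sum of terms
$$\mathcal T=z\sum_\xi c(\xi)\,\hat\phi_2(\xi)\,\hat\phi_3(-\xi-\eta).$$
For some signs $\iota_1,\iota_2,\iota_3$, the number $z$ is a coordinate component of $(i\eta)^{\otimes j}\otimes u_\eta^{\iota_1}$, and $\phi_2,\phi_3$ are components of half waves with signs $\iota_2,\iota_3$. The coefficient $c$ is a polynomial in $\gamma^{\pm1}$ and the three unit directions, possibly multiplied by inverse lengths of the frequencies. We set $c(0)=c(-\eta)=0$.

**Step 3: vanishing at resonance.** Let $\Omega=\iota_1|\eta|+\iota_2|\xi|+\iota_3|\xi+\eta|$. We claim that
$$|c|\le C\min(1,|\Omega|^{1/2}).\tag{22}$$

Suppose first that all three directions are $\pm\nu$. Rotation through a right angle about $\nu$ fixes $\nu$ and acts as $-1$ on $\mathrm{TT}(\nu)$. It therefore reverses the sign of each of the three arguments of $\mathcal C$. Since $\mathcal C$ is rotation invariant, $c=0$. In general, then, $|c|$ is at most $C$ times the distance of the three directions from a collinear configuration.

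Nonzero frequencies have length at least $1/C$. If the three signs agree, then $|\Omega|\ge1/C$ and (22) follows. Otherwise let $\xi_1,\xi_2$ be the two frequencies carrying the same sign, with directions $\nu_1,\nu_2$. Then
$$|\Omega|=|\xi_1|+|\xi_2|-|\xi_1+\xi_2|=\frac{|\xi_1||\xi_2|\,|\nu_1-\nu_2|^2}{|\xi_1|+|\xi_2|+|\xi_1+\xi_2|}\ge\frac{|\nu_1-\nu_2|^2}{C}.$$
The direction of $\xi_1+\xi_2$ lies on a shortest arc from $\nu_1$ to $\nu_2$. This proves (22).

**Step 4: the correcting symbol.** Put
$$\mu=\rho^{2/5},\qquad b=\frac{c}{\mu+i\Omega}.$$
We need the bounds
$$|b|\le C\mu^{-1/2},\qquad|b'|\le C\rho\mu^{-2}\langle\eta\rangle,\qquad|b(\xi+\theta)-b(\xi)|\le C\mu^{-2}\frac{\langle\eta\rangle\langle\theta\rangle}{\langle\xi\rangle}.\tag{23}$$
The first follows from (22). For the others, extend $c$ and $\Omega$ to real $\xi$ by their formulas, and observe that
$$|\Omega'|\le C\rho(|\eta|+|\Omega|),\qquad|\nabla_\xi\Omega|\le C\frac{|\eta|+|\Omega|}{|\xi|}\quad\text{(the latter for }|\xi|\ge2|\eta|).$$
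If $\iota_2=\iota_3$, these hold because $|\xi|+|\xi+\eta|\le|\Omega|+|\eta|$. If $\iota_2=-\iota_3$, they follow from the mean value theorem applied to $\partial_\tau|\xi|$ and $\nabla_\xi|\xi|$.

Together with $c'=O(\rho)$ and $\mu'=O(\rho\mu)$, this gives the second bound in (23). The third follows from the first when $|\xi|\le4(|\eta|+|\theta|)$. Otherwise $|\nabla_\xi c|\le C/|\xi|$ on the segment from $\xi$ to $\xi+\theta$, and we integrate $|\nabla_\xi b|\le C\mu^{-2}\langle\eta\rangle/|\xi|$ along it.

When $\iota_2=\iota_3$, the inequality $|\xi|\le|\Omega|+|\eta|$ also gives
$$|b(\xi)|\le C\mu^{-1}\langle\eta\rangle/\langle\xi\rangle.\tag{24}$$

**Step 5: differentiating the correction.** Define
$$F=z\sum_\xi b(\xi)\hat\phi_2(\xi)\hat\phi_3(-\xi-\eta)=O(\rho^3\mu^{-1/2}\langle\eta\rangle^{j-s}).$$
Since $i\Omega b=c-\mu b$, equations (14), (20) and (23) give
$$F'=\mathcal T+O\big((\rho^3\mu^{1/2}+\rho^4\mu^{-2})\langle\eta\rangle^{1+j-s}\big)+iz\sum_{\xi,\theta}d(\xi,\theta)\hat\phi_2(\xi)\hat\phi_3(-\xi-\theta-\eta),$$
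where
$$d=b(\xi+\theta)\ell_\theta^{\iota_2}(\xi)+b(\xi)\ell_\theta^{\iota_3}(-\xi-\theta-\eta).$$
We claim that $|d|\le C\rho\mu^{-2}\langle\eta\rangle\langle\theta\rangle^{-9}$, uniformly in $\xi$. For $\iota_2=\iota_3$ this follows from (21) and (24). For $\iota_2=-\iota_3$, (21) gives
$$d=\big(b(\xi+\theta)-b(\xi)\big)\ell^{\iota_2}_\theta(\xi)+b(\xi)\big(\ell^{\iota_2}_\theta(\xi)-\ell^{\iota_2}_\theta(\xi+\theta+\eta)\big),$$
and the claim follows from (21) and (23).

Apply Cauchy–Schwarz in $\xi$ and sum over $\theta$. The last term in $F'$ is then $O(\rho^4\mu^{-2}\langle\eta\rangle^{1+j-s})$. Finally, $\rho^3\mu^{1/2}=\rho^4\mu^{-2}=\rho^{3+\delta}$ and $\rho^3\mu^{-1/2}\le\rho^{2+\delta}$. This proves (19). ∎

## 5. Almost conserved wave actions

For $\xi\ne0$, define
$$n_\xi=\frac{e_\xi}{8\rho^2|\xi|}.$$

**Lemma 5.** For $\tau_1\le\tau_2$, we have $|n_\xi(\tau_2)-n_\xi(\tau_1)|\le C\rho(\tau_1)^\delta\langle\xi\rangle^{-s}$.

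*Proof.* Differentiate $e_\xi$ using (9) and $\gamma'=2\sigma+O(\rho^3)$. The Fourier coefficients of $\mathcal L_X\gamma$, $\partial^2N$ and $f\gamma$ are orthogonal to $\mathrm{TT}(\nu)$. By (8), they contribute only quartic errors. With $Q_1=Q-h^{kl}\partial_k\partial_lh$, we obtain
$$\begin{aligned}e_\xi'={}&-4H|\hat p|^2-2\sigma(\nu,\nu)|\xi|^2|\hat h|^2+4\operatorname{Re}\operatorname{tr}\big[\sigma\big(\hat p\,\overline{\hat p}-|\xi|^2\hat h\,\overline{\hat h}\big)\big]\\&+2\operatorname{Re}\langle\hat Q_1,\hat p\rangle+O(\rho^4\langle\xi\rangle^{1-2s}).\end{aligned}$$
Apply (18) to the first line. Apply Proposition 4, with $Z_1=p$ and $\eta=-\xi$, to the cubic term. This gives
$$e_\xi'=-\big(2H+\sigma(\nu,\nu)\big)e_\xi+\langle\xi\rangle^{1-s}\mathcal N_3.$$
On the other hand, $(\log(\rho^2|\xi|))'=-2H-\sigma(\nu,\nu)+O(\rho^3)$. Hence $n_\xi'=\langle\xi\rangle^{-s}\mathcal N_1$, and (17) applies. ∎

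Put $n_\xi^*=n_\xi(T)\ge0$. Lemma 5, (1) and (16) give, for all Euclidean unit vectors $v$,
$$\sum|n_\xi-n_\xi^*|\langle\xi\rangle=O(\rho^\delta),\qquad\sum n_\xi^*\langle\xi\rangle\le C_0,\qquad\sum n_\xi^*\frac{(\xi\cdot v)^2}{\langle\xi\rangle}\ge c_0.\tag{25}$$

## 6. The mean geometry

We show that the mean metric moves like a damped particle in a convex potential.

Let $\mathcal P$ be the symmetric space of positive definite $3\times3$ matrices of determinant one. Write a tangent vector at $q$ as $2qB$, where $B$ is trace-free and $q$-self-adjoint. Its length is $|B|=(\operatorname{tr}B^2)^{1/2}$, and the geodesics are $\lambda\mapsto qe^{2\lambda B}$. Define
$$U(q)=\sum n_\xi^*|\xi|_q,\qquad\Theta(q)^i{}_j=\sum n^*_\xi\frac{(q^{ik}\xi_k\xi_j)^{\rm tf}}{|\xi|_q}.$$
Then $dU(2qB)=-\operatorname{tr}(B\Theta)$. By (25), the derivatives of $U$ are bounded on compact sets, uniformly in $T$, $M$ and $\varepsilon$.

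**Lemma 6.** We have $U\ge c_0$, and $U$ has a unique minimum point $q_*$. Each set $\{U\le C_0\}$ lies in a compact set depending only on $s$ and $L$. On $\{U\le C_0\}$, the quantities $U-U(q_*)$, $|\Theta|^2$ and $\operatorname{dist}(q,q_*)^2$ are comparable, with constants depending only on $s$ and $L$.

*Proof.* Let $\lambda_1\le1$ be the least eigenvalue of $q$, with Euclidean unit eigenvector $v$. Then $|\xi|_q\ge\lambda_1^{-1/2}|\xi\cdot v|$, so (25) gives $U\ge c_0\lambda_1^{-1/2}$. Since $\det q=1$, the lower bound and compactness follow.

Along a geodesic, $|\xi|_{qe^{2\lambda B}}=|e^{-\lambda B^{T}}\xi|_q$. Its second derivative at $\lambda=0$ is
$$\frac{2|B^T\xi|_q^2}{|\xi|_q}-\frac{\langle B^T\xi,\xi\rangle_q^2}{|\xi|_q^3}\ge\frac{|B^T\xi|_q^2}{|\xi|_q}.$$
So $U$ is geodesically convex, and its sublevel sets are convex. Applying (25) to the columns of $B$ shows that its Hessian lies between $c_0$ and $C_0$ on the given sublevel set. The remaining claims follow by Taylor's formula along geodesics from $q_*$. ∎

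Since $g$ has unit volume and $\int h=0$, we have $\det\gamma=1+O(\rho^2)$. Set
$$q=(\det\gamma)^{-1/3}\gamma,\qquad\chi=H/\rho,\qquad r=\int_0^\tau\rho\,d\tau.$$
Let a dot denote $d/dr$, and define $B$ by $\dot q=2qB$. By Lemma 3,
$$B=\gamma^{-1}\sigma/\rho+O(\rho)=S/\rho+O(\rho).$$

**Proposition 7.** We have $C_0^{-1}I\le\gamma\le C_0I$, $c_0\le\chi\le C_0$ and $|\sigma|\le C_0\rho$. Moreover,
$$|B|+\operatorname{dist}(q,q_*)\le C_0e^{-c_0r},\qquad\int_0^T|\sigma|\,d\tau\le C_0.\tag{26}$$

*Proof.* By (11), (18) and (25),
$$(S/\rho)'=-\chi S+\rho\,\Theta(q)+\mathcal N_1.$$
Write the last term as $F'+G$ and put $\Sigma=S/\rho-F$. Using also (10), we get
$$\Sigma=B+O(\rho^\delta),\qquad\dot\Sigma=-\chi B+\Theta+O(\rho^\delta),\qquad3\chi^2=\tfrac12|B|^2+U+O(\rho^\delta).\tag{27}$$
Hence $W=\frac12\operatorname{tr}\Sigma^2+U(q)$ satisfies
$$\dot W=-\chi|B|^2+O(\rho^\delta).$$
Since $\chi>0$ and $\int\rho^\delta dr=O(\varepsilon^\delta)$, it follows that $|B|^2+U\le C_0$. Lemma 6 and (27) now give the bounds on $\gamma$, $\chi$ and $\sigma$. As $\dot\rho=-\chi\rho$, we also have $\rho\le\varepsilon e^{-c_0r}$.

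Only $B$ is damped, so we again add a cross term as in [10]:
$$V=W-U(q_*)-\kappa\operatorname{tr}(\Sigma\Theta).$$
By (27),
$$\dot V=-\chi|B|^2-\kappa|\Theta|^2+\kappa\chi\operatorname{tr}(B\Theta)-\kappa\operatorname{tr}(B\dot\Theta)+O(\rho^\delta),$$
and $|\operatorname{tr}(B\dot\Theta)|\le C_0|B|^2$. Put $\mathcal D=|B|^2+|\Theta|^2$. For $\kappa>0$ small depending only on $s$ and $L$, Young's inequality and Lemma 6 give
$$c_0\mathcal D-C\rho^\delta\le V\le C_0\mathcal D+C\rho^\delta,\qquad\dot V\le-c_0\mathcal D+C\rho^\delta.$$
Thus $\dot V\le-c_0V+C\varepsilon^\delta e^{-c_0r}$. Once $C\varepsilon^\delta\le1$, Grönwall's inequality gives $\mathcal D\le C_0e^{-c_0r}$, with a smaller $c_0$. Finally,
$$\int|\sigma|\,d\tau\le\int(C_0|B|+C\rho)\,dr\le C_0.\qquad∎$$

## 7. Global existence

Let $\psi=\partial^sh$, $\pi=\partial^sp$, and
$$E=\int\big(|\pi|^2+g^{kl}\langle\partial_k\psi,\partial_l\psi\rangle\big).$$
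By Proposition 7 and Poincaré's inequality, $E$ is comparable to $\|h\|^2_{H^{s+1}}+\|p\|^2_{H^s}$, with constants $c_0,C_0$.

**Proposition 8.** $E\le C_0\rho^2$.

*Proof.* Differentiate $E$ using (15). Three groups of terms are $O(\rho^4)$.

* The transport terms are $O(\rho^4)$ after integration by parts.
* The principal terms sum to $-2\int N\partial_kg^{kl}\langle\pi,\partial_l\psi\rangle$, and $\partial_kg^{kl}=O(\rho^2)$ by (8).
* The terms with $\mathcal L_X\gamma$, $\partial^2N$ and $f\gamma$ are $O(\rho^4)$ by orthogonality and (8), as in Lemma 5.

Since $(g^{kl})'=-2\sigma^{kl}-p^{kl}+O(\rho^2)$, what remains is
$$\begin{aligned}E'={}&-4H\|\pi\|_{L^2}^2+J+O(\rho^4)\\&+2\int\big\langle\pi,\partial^sQ-[\partial^s,h^{kl}]\partial_k\partial_lh\big\rangle-\int p^{kl}\langle\partial_k\psi,\partial_l\psi\rangle.\end{aligned}$$
Here $J$ collects the terms with a factor $\sigma$, including those from differentiating the norms. It satisfies $|J|\le C_0|\sigma|E$.

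Each term on the second line is the integral of a complete contraction of three wave fields, one of which has order $j\le s/2$. Since $1+j-s\le-4$, we can sum (19) over $\eta$. The second line is therefore $\mathcal N_3$. By (18), $-4H\|\pi\|_{L^2}^2=-2HE+\mathcal N_3$.

Hence $y=E/\rho^2$ satisfies
$$y'=J/\rho^2+F'+G,\qquad F=O(\rho^\delta),\quad G=O(\rho^{1+\delta}).$$
Integrating and using (17),
$$y(\tau)\le C_0+C\varepsilon^\delta+C_0\int_0^\tau|\sigma|\,y\,d\tau .$$
Grönwall's inequality and (26) give $y\le C_0$. ∎

Propositions 7 and 8 give (B) with a constant $C_0$ independent of $M$. Fix $M=2C_0$, and then fix $\varepsilon_0$. By continuity, (B) holds on the maximal interval $[0,T_*)$ of smooth existence in our gauge.

Suppose $T_*<\infty$. Since $a'=\varepsilon\chi$, the function $a$ is bounded and $H$ is bounded away from zero. For $m>s$, let $E_m$ be the energy above with $m$ in place of $s$. Elliptic regularity for (6), the Moser product and commutator inequalities, and (B) give
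$$\|N\|_{H^{m+2}}+\|X\|_{H^{m+2}}\le C_m(1+E_m^{1/2}).$$
The same integrations by parts as above, with the Moser inequalities for the remaining terms, give $E_m'\le C_m(1+E_m)$. So all Sobolev norms stay bounded, and by (3)–(6) the solution extends smoothly to $\tau=T_*$.

The limit is a smooth CMC vacuum data set in harmonic coordinates with $H>0$, so the local construction restarts there. The two pieces join smoothly, since (3)–(6) and the normalizations determine all time derivatives. This contradicts maximality. Hence $T_*=\infty$.

## 8. Proof of Theorem 1

### Asymptotics

Since $a'=\varepsilon\chi$, the scale factor is comparable to $1+\varepsilon\tau$. Thus $\rho\to0$, and each $n_\xi$ converges by Lemma 5. Apply Section 6 on $[0,\infty)$ with $n^*_\xi=\lim n_\xi$.

We have $\dot a=\chi a$, so $e^{-r}\le a^{-1/C_0}$. By (26) and (27), for some $\beta\in(0,\frac12)$ depending only on $s$ and $L$,
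$$\gamma=q_*+O(a^{-2\beta}),\qquad\chi=\chi_*+O(a^{-2\beta}),\qquad\chi_*=\sqrt{U(q_*)/3}>0.$$
Define $t=\int_0^\tau a\,d\tau$. Then $d(a^2)/dt=2\varepsilon\chi$, so
$$a^2=2\varepsilon\chi_*t\,(1+O(t^{-\beta})).$$
Constants in statements about $t\to\infty$ may depend on $\varepsilon$. Now $\bar g=a^2(\gamma+h)$, $\bar X=X/a$ and $\operatorname{tr}K=3\varepsilon\chi/a^2$. This proves (b), with $g_\infty=2\varepsilon\chi_*q_*$.

By the Gauss and Codazzi equations, (7) and (8), the electric and magnetic parts of the curvature have orthonormal components, up to sign,
$$\tfrac12a^{-2}\big(\Delta_\gamma h+O(\rho^2)\big),\qquad\tfrac12a^{-2}\big(\operatorname{curl}_\gamma\Pi p+O(\rho^2)\big).$$
Both brackets are $O(\rho)$ pointwise. Their squared $L^2$ norms sum to $\sum|\xi|^2e_\xi+O(\rho^3)\ge c_0\rho^2$, by (25). So $\sup_x|\mathrm{Rm}|$ is comparable to $\varepsilon a^{-3}$, which proves (c).

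### Completeness

Consider a future-directed causal geodesic starting on the initial slice, with affine parameter $\lambda$ and tangent $Y$. Write $\mathbf g(Y,Y)=-m^2$, and put
$$y_i=\mathbf g(Y,\partial_i),\qquad\mathcal E=(m^2a^2+g^{ij}y_iy_j)^{1/2},\qquad v^i=g^{ij}y_j/\mathcal E.$$
Then $|v|_g\le1$ and $d\lambda/d\tau=a^2N/\mathcal E$. With $\tau$ as parameter, $(x,y)$ follows the Hamiltonian $N\mathcal E-X^iy_i$. Hamilton's equations give $x'=v+O(\rho^2)$, $v'=O(\rho)$, and
$$(\log\mathcal E)'=H(1-|v|_g^2)-\sigma(v,v)-\tfrac12p(v,v)+O(\rho^2).\tag{28}$$
In particular, the geodesic reaches every slice.

We claim that $p(v,v)=\mathcal N_1$ along it. By (8),
$$p(v,v)=\tfrac12\sum_{\pm,\,\xi\ne0}z_\xi^\pm+O(\rho^2),\qquad z_\xi^\pm=(\Pi_\xi u_\xi^\pm)(v,v)\,e^{i\xi\cdot x}.$$
Fix one term $z$, and let $\Omega=\xi\cdot v\pm|\xi|$. By (14),
$$z'=i\Omega z+O(\rho^2\langle\xi\rangle^{1-s}),\qquad\Omega'=O(\rho\langle\xi\rangle).$$
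Transversality and $|v|^2\le1+C\rho$ give
$$|z|\le C\rho\langle\xi\rangle^{-s}\big(|v|^2-(\nu\cdot v)^2\big)\le C\rho\langle\xi\rangle^{-s}(|\Omega|+\rho).$$
With $\mu=\rho^{2/5}$, the function $F=z/(\mu+i\Omega)$ is therefore $O(\rho\langle\xi\rangle^{-s})$, and
$$F'=z-\mu F+O(\rho^2\mu^{-1}\langle\xi\rangle^{1-s}).$$
So $z=\langle\xi\rangle^{1-s}\mathcal N_1$, and summing over $\xi$ proves the claim.

Integrating (28) with (17) and (26) gives $\mathcal E\le C\mathcal E(0)\,a$. Hence $\int_0^\infty a^2N\mathcal E^{-1}d\tau=\infty$, and the geodesic is future complete.

The slices are compact Cauchy surfaces of the spacetime we have built, so it embeds in the maximal development [8]. Every point to the future of the initial slice lies on a causal geodesic from that slice. Such geodesics are complete within our spacetime, which is therefore the whole future of the slice. Every inextendible causal geodesic meets the initial slice, so (a) follows. ∎

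## 9. Proof of Corollary 2

**(i)** Rescale to unit volume and pass to harmonic coordinates. Both operations are smooth in $\lambda$. Apart from constant factors, they change the first variation only by a Lie derivative and a multiple of the flat metric. Neither has a transverse traceless part at nonzero frequency.

By the spanning assumption, the left side of (2) is at least $2c|\lambda|-O(\lambda^2)$ for some $c>0$, uniformly in $v$. So (1) and (2) hold with $\varepsilon=c|\lambda|$ and a fixed $L$, and Theorem 1 applies for small $\lambda\neq0$.

**(ii)** By Bieberbach's theorem, a closed flat three-manifold is $(\mathbb T^3,\gamma)/\mathcal G$. Here $\gamma$ is constant, and $\mathcal G$ is a finite group of isometries that acts freely and contains no nontrivial translation.

No element of $\mathcal G$ has linear part $-I$, since it would have a fixed point. So the frequencies $\xi$ sent to $\pm\xi$ by a nontrivial element lie in finitely many proper subspaces. Choose three linearly independent frequencies of distinct lengths outside these subspaces. Take a nonzero real transverse traceless mode at each, and average their sum over $\mathcal G$. This gives an invariant transverse traceless tensor $P$ whose frequencies span $\mathbb R^3$.

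We use the conformal method. Seek $\varphi$ with $\int\varphi=1$ and
$$-8\Delta_\gamma\varphi=\lambda^2\big(|P|^2\varphi^{-7}-6\chi_0^2\varphi^5\big),\qquad\chi_0:=\Big(\frac{\int|P|^2\varphi^{-7}}{6\int\varphi^5}\Big)^{1/2}.$$
The right side has mean zero, and $\Delta_\gamma$ is invertible on functions of mean zero. The implicit function theorem gives a smooth solution $\varphi=1+O(\lambda^2)$, which is $\mathcal G$-invariant by local uniqueness. Then
$$g_\lambda=\varphi^4\gamma,\qquad K_\lambda=\lambda(\varphi^{-2}P+\chi_0g_\lambda)$$
solve the vacuum constraints with constant mean curvature $3\lambda\chi_0$. They satisfy the hypothesis of (i) and converge to $(\gamma,0)$ as $\lambda\to0$.

Fix a small $\lambda>0$, and consider any vacuum data on the quotient that are sufficiently $C^\infty$-close to $(g_\lambda,K_\lambda)$. The operator $-\Delta+|K_\lambda|^2$ is invertible. By Cauchy stability [18] and the implicit function theorem, their development contains a CMC Cauchy surface whose induced data are close to $(g_\lambda,K_\lambda)$ in any prescribed Sobolev norm.

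Lift these data to $\mathbb T^3$, rescale, and pass to harmonic coordinates. The strict inequalities (1) and (2) persist, so Theorem 1 applies. The group $\mathcal G$ acts on the resulting spacetime by isometries. It preserves each CMC slice, by uniqueness of slices with given nonzero mean curvature [17], and it commutes with the normal flow. So it acts freely, and the quotient is a future complete development. The union of these neighbourhoods, over all flat metrics and all small $\lambda>0$, is the required open set. ∎
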